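# Superfluid–Mott transition of qubit-photon bound states in two and higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Arrays of quantum emitters (QEs) coupled to a photonic lattice are expected to undergo a superfluid–Mott insulator transition, but the evidence has been numerical or of mean-field type. We prove that the transition occurs in the full QE-photon Hamiltonian in every dimension $D\ge2$, at every integer filling and for every QE spacing. At weak coupling, the photon correlation function is close to an explicit positive constant at all distances, uniformly in the system size. At strong coupling the system is a gapped insulator. Superfluidity fails at weak coupling only for unit filling and sufficiently negative detuning, and we locate this threshold exactly. In one dimension we prove coherence over stretched-exponentially long distances. The proof shifts photon currents along random loops in space and imaginary time, and does not use reflection positivity.

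## 1. Introduction

A QE coupled to a bath of finite bandwidth binds one or several photons [1–3]. In an array these bound states overlap, and the resulting polaritons hop and repel each other. Their localization length is set by the QE-bath coupling, so this coupling should drive a transition from an insulator to a superfluid.

Shi, Wu, González-Tudela and Cirac [4] described such arrays analytically for up to three excitations. For many excitations they found the transition numerically, in a chain with 80 QEs and one excitation per QE, and they proposed higher-dimensional baths as a next step. With a QE on every site, the model is the Jaynes–Cummings–Hubbard model, whose Mott lobes are known from mean-field theory and numerics [5–7]. Arrays with Kerr nonlinearities have been studied more recently by simulations and approximate models [8].

The insulating side of such transitions is accessible to convergent expansions [9,10]. The difficulty lies on the superfluid side. For hard-core bosons at half filling in a staggered potential, a transition was proved using reflection positivity [11], which is not available here. For the Bose–Hubbard model, a transition has been proved within the Gutzwiller mean-field functional [12].

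The closest result is the recent proof of condensation in dilute three-dimensional continuum gases [13]. It compares the distributions obtained by placing a tagged particle in two distant cells. Particles are shifted along random spatial routes that detour around bad cells, and a second moment is bounded by the encounters of two routes. Unpredictable paths and this use of them go back to Refs. [14–17]. Our proof follows the same general strategy. Routes confined to one time slice, however, need three spatial dimensions.

In this work we replace them by closed loops in space and imaginary time, which makes two spatial dimensions sufficient. This rests on an exact representation of part of the photon field as an integer current with local weights. We obtain long-range order for all $D\ge2$, together with the asymptotic value of the condensate density. To our knowledge, this is the first proof of the transition for a QE-photon lattice, and the first proof of condensation for this model in any dimension.

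Section 2 defines the model and states the results. Section 3 collects general properties of the ground state. Sections 4 and 5 treat the insulator and the superfluid, and Sec. 6 concludes. The longer derivations are in the appendices.

## 2. Setup and phase diagram

### 2.1. Model

The bath is the torus $\Lambda=(\mathbb Z/L\mathbb Z)^D$. A QE sits at each site $j$ whose coordinates are multiples of $d$, where $d$ divides $L$. There are $z=d^D$ sites per QE and $N_b=L^D/z$ QEs. With $n_x=a_x^\dagger a_x$ and $m_j=\sigma_j^+\sigma_j^-$,

$$
H=J\sum_{\langle xy\rangle}(a_x-a_y)^\dagger(a_x-a_y)+\Delta\sum_jm_j-\Omega\sum_j(a_j^\dagger\sigma_j^-+\mathrm{H.c.}),\tag{1}
$$

where $J,\Omega>0$. Up to the sign change $\sigma^\pm\to-\sigma^\pm$, this is the model of Ref. [4]. The hopping matrix $h$ has dispersion $\varepsilon_{\mathbf k}=2J\sum_i(1-\cos k_i)$. Distances are measured in the maximum norm.

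The excitation number $\hat N$ is conserved. In each sector, $H$ is irreducible and has nonpositive off-diagonal elements in the occupation basis. Its ground state $\Psi_N$, of energy $E_N$, is therefore unique, positive and invariant under translations of the QE array. We fix a filling $\nu>0$, put $N=\lfloor\nu N_b\rfloor$, and define

$$
F_{xy}=\langle\Psi_N|a_x^\dagger a_y|\Psi_N\rangle,\qquad \kappa_N=E_{N-1}-E_N,\qquad G_N=\kappa_N-\kappa_{N+1}.
$$

Here $G_N$ is the charge gap. We also write $K_\kappa=H+\kappa\hat N$.

### 2.2. QEs as hard-core bosons

Add one vertex to $\Lambda$ for each QE. The excitations are then bosons on the enlarged graph, subject to the constraint that no QE vertex is doubly occupied. Their one-particle Hamiltonian $\mathfrak h$ equals $h$ on $\Lambda$, $\Delta$ on QE vertices, and $-\Omega$ between a QE and its site.

Let $\psi$ be the normalized first-quantized ground state. Let $\mathbb W$ give a path the weight $e^{-\int\mathfrak h_{\omega\omega}dt}$, times $J\,dt$ for each hop in $\Lambda$ and $\Omega\,dt$ for each emission or absorption. The Feynman–Kac formula defines a stationary process of $N$ labelled paths, whose law on $[s,t]$ is

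$$
\mathbb P(d\omega)=e^{(t-s)E_N}\psi(\omega(s))\,\psi(\omega(t))\,\mathbf 1[\text{no QE is ever doubly occupied}]\prod_{i=1}^N\mathbb W(d\omega_i).\tag{2}
$$

The occupation configuration $\eta$ at time zero has law $\Psi_N(\eta)^2$. On paths that stay in $\Lambda$, $\mathbb W$ is the law of the random walk with transition kernel $p_t=e^{-th}$.

### 2.3. Mean-field limit

For $\kappa>0$, a uniform product state has optimal $K_\kappa$-energy per QE

$$
g(\kappa)=\min_{0\le p\le1,\ \alpha\ge0}\Big[(\Delta+\kappa)p+z\kappa\alpha^2-2\Omega\alpha\sqrt{p(1-p)}\Big],\tag{3}
$$

as in the Dicke theory of polariton condensates [18]. The minimizer is

$$
p=\frac12-\frac{z\kappa(\Delta+\kappa)}{2\Omega^2}\ \ \text{(clipped to }[0,1]),\qquad \alpha=\frac{\Omega\sqrt{p(1-p)}}{z\kappa}.
$$

The function $g$ is concave, and $g'=p+z\alpha^2$ decreases continuously from $\infty$ to $0$. Where $0<p<1$, $g'$ is a nonconstant rational function, so it decreases strictly. The value $p=1$ is reached only if $\Delta\le-2\Omega/\sqrt z$. Hence, unless

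$$
\nu=1\quad\text{and}\quad\Delta\le-2\Omega/\sqrt z,\tag{4}
$$

the equation $g'(\kappa_0)=\nu$ has a unique solution, and there $0<p<1$ and $\alpha>0$. Below, $\alpha$ denotes this value. For example, $\Delta=0$ and $\nu=1$ give $p=1/3$ and $\alpha^2=2/(3z)$.

### 2.4. Main results

**Theorem 1 (weak coupling).** *Fix $D$, $d$, $\nu>0$ and $\Delta/\Omega$, outside the case (4). For every $0<\epsilon<\alpha^2/2$ there are $c,C,J_*>0$ such that the following holds for $J/\Omega\ge J_*$ and all sufficiently large $L$.*

*(a) If $D\ge2$, then $|F_{xy}-\alpha^2|\le\epsilon$ for all $x,y\in\Lambda$, and $G_N\le C\Omega/L^D$.*

*(b) If $D=1$, then $|F_{xy}-\alpha^2|\le\epsilon$ for $|x-y|\le R_*=\exp[c(J/\Omega)^{1/4}]$, and $G_N\le C\Omega/R_*$.*

The threshold $J_*$ does not depend on $L$. Part (a) thus gives off-diagonal long-range order in the thermodynamic limit at fixed couplings. The photon condensate fraction tends to one as $J/\Omega\to\infty$.

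**Theorem 2 (strong coupling).** *Fix $D\ge1$, $d$, $\Delta/\Omega$ and an integer $\nu\ge1$. For sufficiently small $J/\Omega$, the gap $G_N$ is bounded below by a positive constant and the eigenvalues of $F$ are bounded above, both uniformly in $L$. Connected correlations of bounded local observables decay exponentially in the thermodynamic limit.*

**Theorem 3 (the exceptional case).** *Let $D\ge1$, $\nu=1$ and $\Delta<-2\Omega/\sqrt z$. Then, uniformly in $L$,*

$$
\liminf_{J\to\infty}G_N\ge\sqrt{\Delta^2-4\Omega^2/z},
$$

*and for large $J$ the eigenvalues of $F$ are bounded. If $\Delta<-2\Omega$, then $G_N\ge\sqrt{\Delta^2-4\Omega^2}$ for every $J$.*

For $D\ge2$ and every integer filling, a transition therefore occurs along each ray of the $(\Delta/J,\Omega/J)$ plane that is not excluded by (4). Theorem 3 shows that the threshold in (4) is sharp.

## 3. General features of the ground state

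**Lemma 1.** *The sequence $\kappa_N$ is positive and nonincreasing. Consequently $\Psi_N$ is a ground state of $K_\kappa$ on the whole Fock space if and only if $\kappa_{N+1}\le\kappa\le\kappa_N$.*

Monotonicity is proved in Appendix A. For positivity, let $A_x=\langle\Psi_{N-1}|a_x|\Psi_N\rangle>0$ and $S=\langle\Psi_{N-1}|\sigma_j^-|\Psi_N\rangle>0$. The matrix elements of $[a_x,H]$ and $[\sigma_j^-,H]$ give

$$
((h+\kappa_N)A)_x=\Omega S\,\mathbf 1[x\text{ carries a QE}],\qquad(\Delta+\kappa_N)S=\Omega\langle\Psi_{N-1}|(1-2m_j)a_j|\Psi_N\rangle.\tag{5}
$$

Summing the first equation over $x$ shows that $\kappa_N>0$.

For real $f$ put $a(f)=\sum_xf(x)a_x$. Evaluate $[a^\dagger(f),[K_\kappa,a(f)]]=\langle f,(h+\kappa)f\rangle$ in $\Psi_N$, with $\kappa=\kappa_{N+1}$. By Lemma 1, the contribution of sector $N+1$ is nonnegative, and that of sector $N-1$ is at least $G_N\|a(f)\Psi_N\|^2$. Since $\kappa_{N+1}\le\kappa_1\le|\Delta|+\Omega$,

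$$
G_N\,\langle f,Ff\rangle\le\langle f,(h+|\Delta|+\Omega)f\rangle.\tag{6}
$$

A gap therefore bounds all eigenvalues of $F$. Conversely, the gap bounds of Theorem 1 follow from its bounds on $F$, by taking $f$ constant on $\Lambda$ or on an interval of length $\lfloor R_*\rfloor$.

## 4. Many excitations: Mott insulator

### 4.1. Strong coupling

We use Theorem 1 of Yarotsky [10]. It concerns a translation-invariant sum of finite-range terms $h_X\ge0$, diagonal in a product basis, each with a unique product ground state of energy zero and gap at least one. The local spaces may be infinite-dimensional. Add translation-invariant forms satisfying $|\phi_X(v,v)|\le s\|h_X^{1/2}v\|^2+s\|v\|^2$, with $s$ small in terms of the dimension and the range. Then the ground state on periodic cubes is unique, has a uniform gap, and converges to a state with exponentially decaying correlations.

*Proof of Theorem 2.* At $J=0$, the lowest energies of a site with a QE are $\lambda_0=0$ and $\lambda_n=\Delta/2-\sqrt{\Delta^2/4+n\Omega^2}$ for $n\ge1$. This sequence is strictly decreasing and strictly convex. Choose $\kappa>0$ with

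$$
\lambda_\nu-\lambda_{\nu+1}<\kappa<\lambda_{\nu-1}-\lambda_\nu .
$$

Each unit cell then has a unique gapped ground state of $K_\kappa$, with $\nu$ excitations. Its photon number is bounded by a constant times one plus its excitation energy. Each hopping term lies between $0$ and $2J(n_x+n_y)$. Yarotsky's theorem thus applies to the lattice of unit cells for small $J$, and gives a uniform gap $\gamma>0$.

Let $N=\nu N_b$. The set of such $J$ for which $\kappa_{N+1}\le\kappa\le\kappa_N$ is closed and contains $0$. On this set, Lemma 1 and the gap force both inequalities to hold with margin $\gamma$, so the set is also open. Hence $G_N\ge2\gamma$ throughout, and (6) bounds $F$. ∎

### 4.2. Unit filling and negative detuning

For $\kappa>0$ let $R=(h+\kappa)^{-1}$, which has nonnegative entries. Summing over the $z$ reciprocal vectors $\mathbf K$ of the array gives

$$
r_x(\kappa)=\sum_jR_{xj}=\frac1z\sum_{\mathbf K}\frac{e^{i\mathbf K\cdot x}}{\varepsilon_{\mathbf K}+\kappa}=\frac1{z\kappa}+O(1/J),\qquad r_x(\kappa)\le\frac1\kappa .\tag{7}
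$$

*Proof of Theorem 3.* The first equation in (5) gives $A_j=\Omega r_0(\kappa_N)S$. By positivity, the matrix element in the second has modulus at most $A_j$. Thus $|\Delta+\kappa_N|\le\Omega^2r_0(\kappa_N)$ for every $N$.

Suppose that $\Delta<0$ and $\Omega^2r_0(\kappa)<|\Delta|-\kappa$ for some $\kappa>0$. Then no $\kappa_N$ equals $\kappa$, either at this coupling or at any smaller positive one. At $\Omega=0$ we have $\kappa_{N_b}=|\Delta|$ and $\kappa_{N_b+1}=0$. Continuity in $\Omega$ gives $\kappa_{N_b+1}<\kappa<\kappa_{N_b}$. So $G_{N_b}$ is at least the length of any interval of such $\kappa$, and the claims follow from (7) and (6). ∎

## 5. Many excitations: superfluid

In this section and in Appendices B–E we set $\Omega=1$, $\Psi=\Psi_N$ and $\kappa=\kappa_N$. Constants $c,C$ depend only on $D,d,\nu,\Delta$. We write $o(1)$ for a quantity whose upper limit in modulus as $L\to\infty$ tends to zero as $J\to\infty$, uniformly in the sites involved.

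### 5.1. Local coherence

Energy estimates control distances up to the healing length, which is of order $\sqrt J$ (Appendix C).

**Lemma 2.** *We have $\kappa=\kappa_0+o(1)$ and $\langle n_x\rangle=\alpha^2+o(1)$. For all $x,y$, $\|a_xa_y\Psi\|^2\le\alpha^4+o(1)$. If $|x-y|$ is at most a fixed multiple of $\sqrt J$, then $\|(a_x-a_y)\Psi\|=o(1)$.*

The task is to extend the last statement to all distances.

### 5.2. Photon currents in space and imaginary time

Let $\ell=\lceil Q\sqrt J\rceil$ and take a time step $T$. The constants $Q$ (large) and $T$ (small) are fixed in Appendix D, independently of $J$.

Choose $L'=\lfloor L/\ell\rfloor$ points on each coordinate circle, with spacings between $\ell$ and $2\ell$. Their products are centres $x_b$, indexed by $b\in(\mathbb Z/L'\mathbb Z)^D$. The small cubes $A_b=x_b+\{0,\dots,\ell-1\}^D$ are disjoint. Each site belongs to at least one and at most $9^D$ of the large cubes $U_b=\{x:|x-x_b|\le4\ell\}$.

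By the local central limit theorem, for large $J$ and $L$,

$$
c_1\ell^{-D}\le p_T(x,y)\le C_1\ell^{-D}\qquad\text{for }|x-y|\le8\ell .
$$

Put $w=9^{-D}c_1\ell^{-D}$. We now use a form of Nummelin's splitting [19]. Suppose a particle stays in $\Lambda$ during step $k$, the interval $[kT,(k+1)T]$, and moves from $x$ to $y$. Give this step the mark $b$ with probability

$$
w\,\mathbf 1[x,y\in U_b]/p_T(x,y).
$$

These probabilities sum to at most one, and the nonzero ones are at least $\theta=9^{-D}c_1/C_1$. All other steps remain unmarked. Given the paths, marks are chosen independently.

A particle marked $b$ in step $k$ passes through the *hub* $(b,k)$. We draw an edge $e$ from $(b,k)$ to $(b',k+1)$ whenever $b'$ equals $b$ or is a nearest neighbour of $b$. A particle passing through both hubs is a *link* on $e$, and the current $q_e$ is the number of these links. Large currents are overwhelmingly likely (Appendix D).

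**Lemma 3.** *For large $J$ and $L$ there is $M\ge c\ell^D$ such that, for every finite set $\mathcal S$ of edges,*

$$
\mathbb P(q_e<2M\text{ for all }e\in\mathcal S)\le e^{-M|\mathcal S|}.
$$

Now restrict to the steps $|k|\le L'+2$. Record only the marks and the positions at multiples of $T$, and cut each recorded trajectory at every hub it visits. A link is then a piece with a single position. Call the multiset of all other pieces the *background* $\beta$.

**Lemma 4.** *Given $\beta$, the current ranges over all nonnegative integer currents with a divergence fixed by $\beta$, with law*

$$
P_\beta(q)\propto\prod_vN_v(q)!\,\prod_e\frac{w_e^{q_e}}{q_e!}.\tag{8}
$$

*Here $N_v(q)$ counts all pieces entering hub $v$, and $w_e=w|U_b\cap U_{b'}|$. Given $\beta$ and $q$, the positions of the links are independent and uniform in the corresponding sets $U_b\cap U_{b'}$.*

*Proof.* A marked step visits no QE, so it is unaffected by the constraint in (2). After summing over its path, its weight is $w\,\mathbf 1[x\in U_b]\,\mathbf 1[y\in U_b]$. Assign the factor $w$ to the incoming piece. The joint weight of the unmarked steps and the two factors $\psi$ are symmetric in the labels, and depend only on $\beta$.

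Consider a multiset of pieces, with multiplicities $s_i$, in which equally many pieces enter and leave each hub. It arises from exactly $N!\prod_vN_v!/\prod_is_i!$ labelled records. Indeed, one makes the copies distinguishable, matches incoming to outgoing pieces at every hub, and labels the $N$ trajectories. Each record is obtained $\prod_is_i!$ times.

Given $\beta$, a collection with $s_{e,y}$ links on $e$ at position $y$ thus has weight proportional to $\prod_vN_v!\prod_{e,y}w^{s_{e,y}}/s_{e,y}!$. The multinomial theorem gives both claims. ∎

### 5.3. Moving an added photon

Let $u_b$ be the uniform probability distribution on $U_b$. Let $P_b$ be the law of $\eta$ after adding one independent photon with law $u_b$.

**Proposition 5.** *Suppose $b$ and $b'$ differ in one coordinate, by $1\le n\le L'/2$. Put $\mathcal L=1$ for $D\ge2$ and $\mathcal L=\log^2(2n)$ for $D=1$. For large $J$ and $L$,*

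$$
\|P_b-P_{b'}\|_1\le C\sqrt{\mathcal L/M}.
$$

The links between layers $k=-1$ and $k=0$ have their positions at time zero. By Lemma 4, adding the photon at $b$ has the same effect on $\eta$ as increasing the current by one on the edge $e_b$ from $(b,-1)$ to $(b,0)$.

Let $\gamma$ be a closed unit current that crosses between these two layers only twice, upward on $e_b$ and downward on $e_{b'}$. Then $q+\gamma$ with a photon added at $b'$ produces the same time-zero distribution as $q$ with a photon added at $b$. It therefore suffices to find a random loop $\gamma$ whose addition barely changes (8). Appendix E constructs such a loop.

### 5.4. Long-range order

*Proof of Theorem 1.* Regard $\Phi_b=\sqrt{P_b}$ as a unit vector in sector $N+1$. Put $\eta(u_b)=\sum_xu_b(x)\eta_x$. The Cauchy–Schwarz inequality gives, for every configuration,

$$
0\le(a^\dagger(u_b)\Psi)(\eta)=\sum_xu_b(x)\sqrt{\eta_x}\,\Psi(\eta-\delta_x)\le\sqrt{\eta(u_b)}\;\Phi_b(\eta).
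$$

By Lemma 2, both sides have squared norm $\alpha^2+o(1)$. If $0\le v\le v'$ pointwise, then $\|v'-v\|^2\le\|v'\|^2-\|v\|^2$. The two sides therefore differ by $o(1)$ in norm.

Lemma 2 also shows that $\eta(u_b)$ has mean $\alpha^2+o(1)$ and variance $o(1)$ under $\Psi^2$. The added photon changes it by $1/|U_b|$. Hence

$$
\|a^\dagger(u_b)\Psi-\alpha\Phi_b\|=o(1).
$$

For $x\in U_b$, Lemma 2 gives $\|(a_x-a(u_b))\Psi\|=o(1)$. Moreover, $\|a(f)\Psi\|\le\|a^\dagger(f)\Psi\|$ and $\|\Phi_b-\Phi_{b'}\|^2\le\|P_b-P_{b'}\|_1$. For $x\in U_b$ and $y\in U_{b'}$ it follows that

$$
\|(a_x-a_y)\Psi\|\le\alpha\|P_b-P_{b'}\|_1^{1/2}+o(1).\tag{9}
$$

If $D\ge2$, apply Proposition 5 once for each coordinate. Since $M\to\infty$, the right side of (9) is $o(1)$ for all $x,y$. If $D=1$, then $M\ge c\sqrt J$. The right side is then as small as desired for $|x-y|\le\exp(c'J^{1/4})$, provided $c'$ is small and $J$ is large.

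Finally, $2F_{xy}=\langle n_x\rangle+\langle n_y\rangle-\|(a_x-a_y)\Psi\|^2$. This proves the bounds on $F$, and (6) gives those on $G_N$. ∎

## 6. Conclusions

We have shown that the QE-photon lattice has both an insulating and a condensed ground-state phase in every dimension $D\ge2$ and at every integer filling. Condensation also holds at all noninteger fillings. The proof applies to the full Hamiltonian, without a photon cutoff or a Markov approximation.

Several questions remain. Here "superfluid" means long-range order with a vanishing charge gap, and we have not bounded the stiffness. We do not determine the critical coupling, show that there is only one transition on each ray, or decide the borderline case of (4). In one dimension, Theorem 1(b) shows that any Mott gap at weak coupling is smaller than every power of $\Omega/J$. It does not prove the Luttinger-liquid behaviour observed in Ref. [4].

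## Appendix A. Convexity of the energy

We use stable polynomials, in the spirit of Refs. [20,21]. A polynomial is *stable* if it has no zeros when all its variables lie in the open upper half-plane. Represent the creation operator at each vertex $v$ of the enlarged graph by a variable $X_v$. Two operations preserve stability of polynomials with constant term one.

The first is free evolution, which is the substitution $X\mapsto e^{-t\mathfrak h}X$. This matrix has positive entries, so it maps the product of half-planes into itself.

The second is deletion of all terms of degree at least two in one variable $X$. Fix the other variables in the upper half-plane. By Hurwitz's theorem the value $f_0$ at $X=0$ is nonzero, so $f=f_0\prod_i(1-X/\rho_i)$ with $\operatorname{Im}\rho_i\le0$. The truncation is $f_0X(1/X-\sum_i1/\rho_i)$. For $\operatorname{Im}X>0$, its last factor has negative imaginary part, so it does not vanish.

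Let $H_0$ be the free boson Hamiltonian and $\Pi$ the hard-core projection. Each sector is finite-dimensional, so $(\Pi e^{-tH_0/k}\Pi)^k\to e^{-tH}$ as $k\to\infty$. By Hurwitz's theorem, $e^{-tH}(1+\sum_{x\in\Lambda}X_x)^{N+1}$ is stable.

Setting all variables equal gives a real-rooted polynomial $\sum_nc_n(t)X^n$ with positive coefficients. Newton's inequalities imply $c_N^2\ge c_{N-1}c_{N+1}$. Positivity of the ground states gives $-t^{-1}\log c_n(t)\to E_n$ as $t\to\infty$. Hence $2E_N\le E_{N-1}+E_{N+1}$. ∎

## Appendix B. Photon excursions

An *excursion* is a maximal stretch of a trajectory in $\Lambda$, from an emission to an absorption. Define a measure $\mu$ on excursions as follows. Sum over the initial QE site, integrate over the initial time, and integrate over the duration $\tau$ with weight $e^{-\kappa\tau}$. For the path, use the random-walk law restricted to paths ending at a QE site.

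**Lemma B.** *For every functional $\phi\ge0$,*

$$
\mathbb E\exp\sum_{\text{excursions }\omega}\phi(\omega)\le\exp\int(e^\phi-1)\,d\mu .
$$

*Proof.* Expand the product of the factors $1+(e^\phi-1)$. It suffices to bound the $k$th factorial moment measure of the excursions by $\mu^{\otimes k}$.

Prescribe $k$ excursions. They are not subject to the hard-core constraint, so their $\mathbb W$-weights factor out of (2). What remains is the expectation in $\Psi$ of a time-ordered product. It contains $\sigma_j^-$ at each emission, $\sigma_j^+$ at each absorption, and propagators $e^{-t(H-E_N)}$ in between.

No combinatorial factor is left over. Choosing which of $n$ particles departs from QE $j$ gives $\sqrt n\,\sigma_j^-$. Returning a particle to make $n$, and symmetrizing, gives $\sigma_j^+/\sqrt n$. These factors cancel because the number starts and ends at $N$.

While $s$ prescribed excursions are in progress, the propagator acts in sector $N-s$. By Lemma 1 its norm is at most $e^{-s\kappa t}$. Since $\|\sigma_j^\pm\|=1$, the expectation is at most $\prod_ie^{-\kappa\tau_i}$. ∎

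Under $\mu$, an excursion through a given point $(x,t)$ splits into a backward and a forward random walk from $x$. Their durations have weight at most

$$
e^{-\kappa(s+s')}\,ds\,ds'.\tag{B1}
$$

The total is at most $\kappa^{-2}$. In particular, $\langle e^{n_x}\rangle\le\exp[(e-1)/\kappa^2]$.

## Appendix C. Proof of Lemma 2

For now let $\kappa$ range over a compact subset of $(0,\infty)$, and let $p=p(\kappa)$ be the minimizer in (3). We have

$$
0\le R_{xy}\le R_{00}=L^{-D}\sum_{\mathbf k}(\varepsilon_{\mathbf k}+\kappa)^{-1}=o(1).
$$

Put $B_x=\sum_jR_{xj}\sigma_j^-$ and $c_x=a_x-B_x$. Completing the square gives

$$
K_\kappa=\sum_{xy}c_x^\dagger(h+\kappa)_{xy}c_y+(\Delta+\kappa)\sum_jm_j-\sum_{ij}R_{ij}\sigma_i^+\sigma_j^- .
$$

For $i\ne j$ we have $\sigma_i^+\sigma_j^-+\mathrm{H.c.}\le m_i(1-m_j)+m_j(1-m_i)$. Thus symmetric weights $t_{ij}\ge0$ satisfy

$$
\sum_{ij}t_{ij}\sigma_i^+\sigma_j^-\le\sum_jt_{jj}+\sum_{ij}t_{ij}m_i(1-m_j).\tag{C1}
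$$

Let $f(s)=(\Delta+\kappa)s-s(1-s)/(z\kappa)$, whose minimum on $[0,1]$ is $f(p)=g(\kappa)$. By (C1) and (7), the spin part of $K_\kappa$ is at least

$$
N_b\,(f(p)-o(1))+f'(p)\sum_j(m_j-p)+\mathcal V,\qquad \mathcal V=\sum_{ij}R_{ij}(m_i-p)(m_j-p)\ge0 .
$$

Optimality of $p$ implies $f'(p)(m_j-p)\ge0$. Hence

$$
K_\kappa\ge N_b\,(g(\kappa)-o(1))+\kappa\sum_xc_x^\dagger c_x+\mathcal V.\tag{C2}
$$

The product state gives the upper bound $N_bg(\kappa)$. The lowest eigenvalue $\Gamma_J(\kappa)$ of $K_\kappa$ therefore equals $N_b(g(\kappa)+o(1))$, locally uniformly in $\kappa$.

By Lemma 1, $N$ is a supergradient of the concave function $\Gamma_J$ at $\kappa_N$. Since $g'=\nu$ only at $\kappa_0$, we obtain $\kappa_N=\kappa_0+o(1)$. From now on $\kappa=\kappa_N$.

**Gradients and density.** The hopping energy of $\Psi$ is at most $2[\Gamma_J(\kappa)-\Gamma_{J/2}(\kappa)]=o(1)N_b$. By translation invariance, $J\|(a_x-a_y)\Psi\|^2=o(1)$ on every bond. The triangle inequality gives the claim for distances of order $\sqrt J$.

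From (C2), $\|c_x\Psi\|=o(1)$ and $\langle\mathcal V\rangle=o(1)N_b$. Projecting on the constant vector gives $\mathcal V\ge(r_0/N_b)[\sum_j(m_j-p)]^2$, so $\langle m_j\rangle=p+o(1)$. The average photon density is then $(\nu-p)/z+o(1)=\alpha^2+o(1)$. The gradient bound makes it constant across a unit cell, up to $o(1)$.

**Second moment.** Let $\xi_x=\sum_jR_{xj}(m_j-p)$. Since $R^2\le R/\kappa$, we have $\sum_x\xi_x^2\le\mathcal V/\kappa$, and so $\|\xi_x\Psi\|=o(1)$. Applying (C1) with $t_{ij}=R_{xi}R_{xj}$ gives

$$
B_x^\dagger B_x\le o(1)+(r_xp+\xi_x)(r_x(1-p)-\xi_x)\le\alpha^2+o(1)+C|\xi_x| .
$$

Write $a_xa_y\Psi=B_xa_y\Psi+a_yc_x\Psi$. All photon moments are bounded, by Appendix B. Therefore

$$
\|B_xa_y\Psi\|^2\le(\alpha^2+o(1))\langle n_y\rangle+C\|n_y\Psi\|\,\|\xi_x\Psi\|=\alpha^4+o(1),
$$

$$
\|a_yc_x\Psi\|^2\le\|c_x\Psi\|\,\|n_yc_x\Psi\|=o(1).\qquad∎
$$

## Appendix D. Proof of Lemma 3

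**Regions without photons cost energy.** Let $A$ be a union of small cubes, $n(A)=\sum_{x\in A}n_x$, and $\Phi$ a unit vector in sector $N$. Take $p$ and $\alpha$ at $\kappa_0$.

Construct a trial density matrix from $\Phi$ in two steps. First reset each QE in $A$ to $\sqrt{1-p}\,|g\rangle+\sqrt p\,|e\rangle$. Then displace the photons by $\alpha\chi$, where $\chi(x)=(1-\operatorname{dist}(x,A)/\sqrt J)_+$.

Since $\langle a_x\rangle_\Phi=\langle\sigma_j^-\rangle_\Phi=0$, the terms of $K_\kappa$ belonging to QEs outside $A$ keep their expectations. The photon energy increases by

$$
\alpha^2\langle\chi,(h+\kappa)\chi\rangle\le(\kappa\alpha^2+C/Q)|A| .
$$

Each QE in $A$ now contributes $(\Delta+\kappa)p-2\alpha\sqrt{p(1-p)}$. Previously it contributed at least $\min(0,\Delta+\kappa)-2\langle n_j\rangle_\Phi^{1/2}$.

The number $\gamma_0=\min(0,\Delta+\kappa_0)-g(\kappa_0)$ is positive, because the strictly convex function $f$ has its minimum in the interior of $[0,1]$. The trial energy is at least $\Gamma_J(\kappa)=E_N+\kappa N$. Using $2\sqrt s\le\gamma_0/4+4s/\gamma_0$, and fixing $Q\ge1$ large, we obtain for large $J$ and $L$

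$$
H-E_N+\frac4{\gamma_0}\,n(A)\ge\frac{\gamma_0}{2z}|A|\qquad\text{in sector }N .
$$

Since also $H-E_N\ge0$, we can fix $0<\lambda\le\kappa_0/4$ and $\rho>0$ such that $H-E_N+\lambda n(A)\ge\lambda\rho|A|$.

Let $\mathcal A$ be a finite union of cells $A_b\times[kT,(k+1)T)$, with space-time volume $|\mathcal A|$. Let $\mathcal N$ be the total time that particles spend in $\mathcal A$. Applying the operator bound in each step of the Feynman–Kac formula gives

$$
\mathbb E\,e^{-\lambda\mathcal N}\le e^{-\lambda\rho|\mathcal A|}.\tag{D1}
$$

**Most photons move freely.** Call a particle *regular* at time $t$ if, throughout $[t-2T,t+2T]$, it stays in $\Lambda$ and within distance $\ell$ of its position at time $t$. Let $\mathcal X$ be the part of $\mathcal N$ contributed at irregular times.

An excursion of duration $\tau$ contributes some $X\le\tau$, so $e^{\lambda X}-1\le\lambda Xe^{\lambda\tau}$. Use (B1) with $\kappa$ replaced by $\kappa-\lambda\ge\kappa_0/4$. Excursions through $(x,t)$ with $\min(s,s')\le2T$ have weight at most $CT$. By Kolmogorov's inequality, each of the two walks travels farther than $\ell$ within time $2T$ with probability at most $4DJT/\ell^2\le4DT$. Lemma B therefore gives

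$$
\mathbb E\,e^{\lambda\mathcal X}\le e^{\lambda CT|\mathcal A|}.
$$

Fix $T$ so that $CT\le\rho/2$. By (D1) and the Cauchy–Schwarz inequality, the regular time $\mathcal Y=\mathcal N-\mathcal X$ satisfies

$$
\mathbb E\,e^{-\lambda\mathcal Y/2}\le e^{-\lambda\rho|\mathcal A|/4}.\tag{D2}
$$

**Regular photons produce links.** Choose $\mathcal S'\subset\mathcal S$ with $|\mathcal S'|\ge|\mathcal S|/(4D+2)$, whose edges have distinct initial hubs $(b,k)$, all with the same parity of $k$. Let $\mathcal A$ be the union of the corresponding cells.

There are at least $\mathcal Y/T$ pairs (particle, step) for which the particle is regular in $\mathcal A$ at some time of that step. For such a pair, the positions at times $kT$, $(k+1)T$ and $(k+2)T$ lie in both large cubes of an edge of $\mathcal S'$. The pair thus produces a link on $\mathcal S'$ with probability at least $\theta^2$. By the parity condition, different pairs use disjoint marks. Hence

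$$
\mathbb E\exp\Big(-\sum_{e\in\mathcal S'}q_e\Big)\le\mathbb E\,e^{-\theta^2\mathcal Y/(2T)}\le e^{-c'\ell^D|\mathcal S'|}.
$$

The last step uses (D2), together with Jensen's inequality if $\theta^2/T<\lambda$. With $M=c'\ell^D/(4D+4)$, Markov's inequality bounds the probability in Lemma 3 by $e^{-(4D+2)M|\mathcal S'|}\le e^{-M|\mathcal S|}$. ∎

## Appendix E. Proof of Proposition 5

Place $b$ at the origin and $b'$ at $n$ along the first axis. For $D\ge2$, use the box of hubs $\{0,\dots,n\}^2\times\{-1-n,\dots,n\}$, whose last coordinate is $k$. For $D=1$, omit the second coordinate. The upper half of the box is $k\ge0$ and the lower half is $k\le-1$. Paths in the box take nearest-neighbour steps of the cubic lattice.

### E.1. Random guides

We first construct a random path from $(b,0)$ to $(b',0)$ in the upper half. Together with its mirror image under $k\mapsto-1-k$, it forms a *guide* $\pi$. The construction is a variant of those in Refs. [14,15]. We claim that two independent guides satisfy

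$$
\mathbb E\,e^{cW/\mathcal L}\le2,\qquad W=\sum_{y\in\pi}e^{-\operatorname{dist}(y,\pi')}.\tag{E1}
$$

For $D\ge2$, take independent uniform variables $\vartheta_{l,i}\in[0,1]^2$ and set

$$
\varphi(t)=\sum_{l\ge0}\ \sum_{i\ge1,\ (i+1)2^l\le n}A_l\,\vartheta_{l,i}\,(1-|2^{-l}t-i|)_+,\qquad A_l=(1-2^{-1/4})\,2^{3l/4}.
$$

For $D=1$, take $\vartheta_{l,i}\in[0,1]$ and $A_l=2^l/\log_2(2n)$. In both cases $\varphi$ is nonnegative and 1-Lipschitz, and it vanishes at $0$ and $n$. Join the points $(t,\lfloor\varphi(t)\rfloor)$, $t=0,\dots,n$, by shortest paths. The Lipschitz bound gives

$$
W\le C\sum_{t=0}^nY_t,\qquad Y_t=e^{-|\varphi(t)-\varphi'(t)|/2}.
$$

Let $t_0=-1<t_1<\dots<t_r\le n$, and put $s=\min(t_r-t_{r-1},\,n+1-t_r)$. If $s\ge4$, choose $l$ with $4\cdot2^l\le s<8\cdot2^l$, and let $i$ be the integer nearest to $2^{-l}t_r$. The tent function with indices $(l,i)$ occurs in $\varphi$. It is at least $1/2$ at $t_r$ and vanishes at all earlier $t_1,\dots,t_{r-1}$.

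Averaging over $\vartheta_{l,i}$ alone bounds $Y_{t_r}$ by $CA_l^{-2}\le Cs^{-3/2}$ for $D\ge2$. For $D=1$ the bound is $C/A_l\le C\log(2n)/s$. For $s<4$ the same bounds follow from $Y_t\le1$. Their sum over $t_r$ is at most $C\mathcal L$, so by induction

$$
\sum_{t_1<\dots<t_r}\mathbb E\,Y_{t_1}\cdots Y_{t_r}\le(C\mathcal L)^r .
$$

For $0\le x\le1$ we have $e^{x\sum Y_t}\le\prod_t(1+2xY_t)$. Expanding the product proves (E1).

### E.2. Detours

For a current $q$, call a hub of the box *bad* if some incident edge has $q_e<M$. Split the bad set into components, joining hubs at distance one. Let $\mathcal B_\pi$ be the union of the components that meet $\pi$. Define

$$
Z=\big(\pi\cup\{v\text{ in the box}:\operatorname{dist}(v,\mathcal B_\pi)\le1\}\big)\setminus\mathcal B_\pi .
$$

No hub of $Z$ is bad. By a fixed rule depending only on $Z$, choose a simple path in $Z$ from $(b,0)$ to $(b',0)$ in the upper half, and one from $(b',-1)$ to $(b,-1)$ in the lower half. If either does not exist, we say that the construction *fails*.

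These paths are converted into a current as follows. A vertical step is already an edge. A horizontal step from $(b_1,k)$ to $(b_2,k)$ is routed through $(b_2,k+1)$ in the upper half and through $(b_2,k-1)$ in the lower half, using one edge forward and one backward. Closing the loop with $e_b$ and $e_{b'}$ gives a divergence-free current $\gamma(q,\pi)$. It has four properties:

1. It crosses between layers $-1$ and $0$ exactly as required in Sec. 5.3.
2. It satisfies $|\gamma_e|\le2$.
3. Every edge in its support is incident to a hub of $Z$, and so has $q_e\ge M$.
4. It depends on $q$ only through $\mathcal B_\pi$.

*If the construction fails, some connected set of bad hubs meets every guide.* To see this, choose in the failing half a minimal set $\mathcal C$, disjoint from $Z$, that meets all paths between the two endpoints.

Such a minimal set is connected through steps of distance one [22]; we recall the argument. If $\mathcal C$ contains an endpoint, it is a single hub. Otherwise suppose that it splits into parts $\mathcal C_1,\mathcal C_2$ at distance at least two. Consider the lattice bonds joining $\mathcal C_1$ to the component of the first endpoint in the complement of $\mathcal C$. No plaquette touches both parts, so each plaquette contains an even number of these bonds. Every closed walk therefore crosses them an even number of times. By minimality, there is a path between the endpoints meeting $\mathcal C$ in just one hub of $\mathcal C_1$, and another meeting it in just one hub of $\mathcal C_2$. Together they cross these bonds exactly once, a contradiction.

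Now $\mathcal C$ meets $\pi$, necessarily at a hub of $\mathcal B_\pi$. Any hub of $\mathcal C$ at distance one from $\mathcal B_\pi$ also lies in $\mathcal B_\pi$, since it is not in $Z$. Hence $\mathcal C\subset\mathcal B_\pi$, which proves the claim.

### E.3. Rare clusters

Call a hub of the box *fragile* if some incident edge carries a current below $2M$. Every hub has $4D+2$ incident edges, and every edge has two ends. By Lemma 3, any $k$ prescribed hubs are all fragile with probability at most $\zeta^k$, where $\zeta=(4D+2)e^{-M/2}$.

Call a set an *obstacle* for $(\pi,\pi')$ if it is connected through steps of distance at most four and comes within distance four of both guides. There are at most $C^k$ such connected sets of size $k$ within distance four of a given $y\in\pi$. Such a set can be an obstacle only if $\operatorname{dist}(y,\pi')\le8k$. For large $M$, therefore,

$$
\sum_{\text{obstacles }\mathcal C}(8\zeta)^{|\mathcal C|}\le C\zeta W\le CW/M.\tag{E2}
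$$

A connected set that meets every guide is an obstacle for every pair of guides. Averaging (E2) and using (E1), we find that the construction fails with probability at most $C\mathcal L/M$.

### E.4. Second moment

Fix $\beta$ and write $P=P_\beta$. Draw $q$ from $P$ and an independent guide $\pi$. Let $P'$ be the law of $q+\gamma(q,\pi)$, with the failing outcomes discarded.

In $\sum_qP'(q)^2/P(q)$, expand the square using two guides, and substitute $\tilde q=q-\gamma-\gamma'$. This current has the prescribed divergence. It is also nonnegative: on the support of $\gamma$ it is at least $M-2$, and elsewhere it equals $q-\gamma'$. Thus

$$
\sum_q\frac{P'(q)^2}{P(q)}=\mathbb E_{\pi,\pi'}\sum_{\tilde q}P(\tilde q)\sum_{(\gamma,\gamma')}\frac{P(\tilde q+\gamma)\,P(\tilde q+\gamma')}{P(\tilde q)\,P(\tilde q+\gamma+\gamma')}.\tag{E3}
$$

The inner sum runs over the pairs satisfying $\gamma=\gamma(\tilde q+\gamma',\pi)$ and $\gamma'=\gamma(\tilde q+\gamma,\pi')$.

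Split the fragile hubs of $\tilde q$ into clusters, joining hubs at distance at most four. Let $\mathcal F$ be the union of the clusters that are obstacles. By property 2, the bad hubs of $\tilde q+\gamma$ and of $\tilde q+\gamma'$ are all fragile for $\tilde q$.

*Number of terms.* Consider a cluster that meets $\pi$ but is not part of $\mathcal F$. It is farther than four from $\pi'$ and from every cluster meeting $\pi'$. By property 3, $\gamma'$ vanishes on all edges incident to it. On this cluster, the bad hubs of $\tilde q+\gamma'$ are therefore those of $\tilde q$. By property 4, $\gamma$ is determined once we specify which hubs of $\mathcal F$ are bad for $\tilde q+\gamma'$. The same holds with the two loops exchanged. The inner sum thus has at most $4^{|\mathcal F|}$ terms.

*Size of a term.* By (8), the ratio in (E3) is a product over hubs and edges of factors

$$
\left[\frac{(s+a)!\,(s+a')!}{s!\,(s+a+a')!}\right]^{\pm1}.
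$$

Here $s$ is $N_v(\tilde q)$ or $\tilde q_e$, and $a,a'$ are its bounded increments under $\gamma,\gamma'$. A factor equals one unless $aa'\ne0$. In that case $s\ge M-2$, and the factor is at most $e^{C/M}$.

A hub touched by both loops lies within distance two of $\mathcal F$, or within distance two of both guides. There are at most $C(|\mathcal F|+W)$ such hubs. For large $M$, the inner sum in (E3) is consequently at most $e^{CW/M}8^{|\mathcal F|}$.

*Averaging.* After averaging over $\beta$, the current $\tilde q$ has its original law, independently of the guides. The set $\mathcal F$ is a disjoint union of obstacles made of fragile hubs. Summing over all such families and using (E2) gives

$$
\mathbb E_{\tilde q}\,8^{|\mathcal F|}\le\prod_{\text{obstacles }\mathcal C}\big(1+(8\zeta)^{|\mathcal C|}\big)\le e^{CW/M}.
$$

We may assume that $\mathcal L/M$ is small, since otherwise the proposition is trivial. Then (E1) and Jensen's inequality yield

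$$
\mathbb E_\beta\sum_q\frac{P'(q)^2}{P(q)}\le\mathbb E_{\pi,\pi'}\,e^{CW/M}\le1+C\mathcal L/M .
$$

Let $f_\beta$ be the failure probability given $\beta$, so that $P'$ has mass $1-f_\beta$. By the Cauchy–Schwarz inequality,

$$
\|P'-P\|_1^2\le\sum_q\frac{P'(q)^2}{P(q)}-1+2f_\beta .
$$

Finally, generate the time-zero configuration from the current as in Lemma 4, and add a photon at $b'$. This maps $P$, averaged over $\beta$, to $P_{b'}$. By Sec. 5.3 it maps $P'$ to $P_b$ with the failing outcomes removed. Such a map cannot increase the $\ell^1$ distance, so

$$
\|P_b-P_{b'}\|_1\le\mathbb E_\beta\big(f_\beta+\|P'-P\|_1\big)\le C\sqrt{\mathcal L/M}.\qquad∎
$$
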